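\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Lim}{\operatorname{Lim}}

\begin{document}
\title{Projections on the $2$-convexified Tsirelson space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the $2$-convexification of Tsirelson's space~$T$, over the real or the complex numbers. We classify the complemented subspaces of~$X$:
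\begin{itemize}
\item every bounded projection on $X$ is similar to a basis projection, so every complemented subspace of $X$ has an unconditional basis;
\item two complemented subspaces of $X$ are isomorphic as soon as each embeds in the other, and the infinite-dimensional isomorphism classes correspond to the closed ideals of $\B(T)$ generated by basis projections of infinite rank.
\end{itemize}
Pe\l czy\'nski's infinite sums are not available in~$X$. We replace them with a proof that $K_0(\B(X))=0$. By contrast, the groups $K_1(\B(X))$ and $K_1(\B(T))$ have the cardinality of the continuum.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}
\noindent
By a \emph{sequence space} we mean a Banach space $E$ in which the unit vectors $(e_j)_{j\in\N}$ form a normalized, $1$-unconditional basis. For $N\subseteq\N$, the \emph{basis projection} $P_N$ maps $E$ onto the closed span $E_N$ of $\{e_j:j\in N\}$. The \emph{$2$-convexification} $E^{(2)}$ is the sequence space with norm $\|x\|=\bigl\||x|^2\bigr\|_E^{1/2}$. For a finite set $F\subset\N$, let $\sigma(F)$ be the norm of the formal identity operator from $E_F$ to~$\ell_1(F)$.

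Our main example is Tsirelson's space $T$, in the form given to it by Figiel and Johnson~\cite{FJ}. Its $2$-convexification $T^{(2)}$ is the standard example of a weak Hilbert space containing no copy of~$\ell_2$. We use only two properties of~$T$, and call a sequence space which has them \emph{of Tsirelson type} (Definition~\ref{def:type}). Our main result says that the obvious projections on $T^{(2)}$ are the only ones.

\begin{theorem}\label{thm:main}
Let $X=E^{(2)}$, where $E$ is $T$ or any other sequence space of Tsirelson type.
\begin{enumerate}
\item For every projection $P\in\B(X)$, there are an invertible operator $U\in\B(X)$ and a set $N\subseteq\N$ such that $UPU^{-1}=P_N$. In particular, every complemented subspace of $X$ has an unconditional basis.
\item For infinite sets $M,N\subseteq\N$, the space $X_M$ embeds in $X_N$ if and only if it embeds complementably, and this happens if and only if
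\begin{equation}\label{eq:crit}
\sup\{\sigma(M\cap J): J\text{ is a finite interval disjoint from }N\}<\infty.
\end{equation}
\item Two complemented subspaces of $X$ are isomorphic whenever each of them embeds in the other.
\end{enumerate}
\end{theorem}

Taking adjoints gives clause~(i) for the dual of $T^{(2)}$ too. Beanland, Kania and Laustsen~\cite{BKL} call a closed ideal of $\B(T)$ \emph{spatial} if it is generated by a non-zero basis projection. The ordered set which they studied turns out to describe all the complemented subspaces of~$T^{(2)}$.

\begin{corollary}\label{cor:poset}
The map $T^{(2)}_M\mapsto\overline{\langle P_M\rangle}\subseteq\B(T)$ is an order isomorphism from the isomorphism classes of infinite-dimensional complemented subspaces of $T^{(2)}$, ordered by embeddability, onto the spatial ideals of $\B(T)$ other than the compact operators. In particular, no class is minimal, and between any two distinct, comparable classes there are continuum many pairwise incomparable ones.
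\end{corollary}

The proof of Theorem~\ref{thm:main} rests on the first part of the following result. The second part shows that the first cannot come from an infinite repetition of~$X$, because that would annihilate both groups.

\begin{theorem}\label{thm:K}
\begin{enumerate}
\item $K_0(\B(X))=0$ for every $X$ as in Theorem~\ref{thm:main}.
\item Let $X$ be $T$ or $T^{(2)}$. Then $K_1(\B(X))$ has cardinality $\mathfrak c$, and the group of invertible operators on $X$ has $\mathfrak c$ connected components.
\end{enumerate}
\end{theorem}

We have not been able to prove Theorem~\ref{thm:main}(i) with $T$ itself in place of~$X$.

Section~\ref{sec:prelim} collects the basic estimates and reduces Theorem~\ref{thm:main} to a key lemma, whose two halves are proved in Sections~\ref{sec:locate} and~\ref{sec:K0}. Section~\ref{sec:K1} deals with Theorem~\ref{thm:K}(ii), and Section~\ref{sec:open} with open questions. First we describe the earlier work.\medskip

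Pe\l czy\'nski~\cite{Pe} proved that $c_0$ and $\ell_p$ are isomorphic to all their infinite-dimensional complemented subspaces. Complete classifications followed for finite sums of these spaces~\cite{EW}, for $\ell_p(\ell_2)$ with $1<p<\infty$~\cite{Od}, and for $(\bigoplus\ell_2^n)_{c_0}$ and its dual~\cite{BCLT}. In each case there are only finitely many infinite-dimensional classes. At the other extreme are spaces constructed to have few operators. Albiac and Ansorena~\cite{AA} have recently shown that if every operator on a space with an unconditional basis is diagonal plus strictly singular, then every complemented subspace has a unique unconditional basis. The space $T^{(2)}$ is of neither kind: it has continuum many classes, and it is isomorphic to its square.

Casazza, Johnson and Tzafriri~\cite{CJT} determined when two subsequences of the basis of $T$ are equivalent, and~\eqref{eq:crit} is a one-sided form of their criterion. Bourgain, Casazza, Lindenstrauss and Tzafriri~\cite{BCLT} proved that $T^{(2)}$ has a unique unconditional basis up to permutation. Casazza and Kalton~\cite{CK} did the same for~$T$, and identified its complemented unconditional basic sequences with subsequences of the basis. These are the closest results to ours, but they concern subspaces which are assumed to have an unconditional basis. Every subspace of $T^{(2)}$ has a Schauder basis~\cite{Jo,NT}, and some have no unconditional basis~\cite{KT}. To our knowledge it was not known whether such a subspace could be complemented.

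The $K$-groups of $\B(X)$ were studied by Laustsen~\cite{La}, and the first complex Banach space with a disconnected general linear group is due to Douady~\cite{Do}. We borrow two ideas from elsewhere. Section~\ref{sec:locate} is a blocking argument in the tradition of Johnson and Zippin~\cite{JZ}. Section~\ref{sec:K0} begins by summing truncations of an operator which recede to infinity, as in the Eilenberg swindle for the Roe algebra of a ray~\cite{HR}. In our setting that sum is not multiplicative, and the main work is to compute the obstruction.

\section{Preliminaries, including the framework of the proof of Theorem~\ref{thm:main}}\label{sec:prelim}
\noindent
The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$. We abbreviate $P_{(k,\infty)}$ to $P_{>k}$ and $X_{(k,\infty)}$ to $X_{>k}$, and so on. For finite sets, $A\leqslant B$ means that $\max A\leqslant\min B$, and similarly for $A<B$. The symbol $\lesssim$ denotes an inequality up to a constant which depends only on the spaces and operators under discussion.

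Let $\G$ be the set of non-decreasing functions $g\colon\N_0\to\N$ which are dominated by some iterate of $n\mapsto2^n$. It contains the constants and is closed under sums, products and compositions. A map $\kappa\colon I\to\N_0$ is \emph{$g$-tame} if $|\{\alpha:\kappa(\alpha)\leqslant k\}|\leqslant g(k)$ for every~$k$, and \emph{tame} if this holds for some $g\in\G$.

\begin{definition}\label{def:type}
A sequence space $E$ is \emph{of Tsirelson type} if it has the following properties.
\begin{enumerate}[label=(T\arabic*)]
\item There is $B\geqslant1$ such that, for all intervals $J_1<\dots<J_m$, all $x_i\in E_{J_i}$ and all $n_i\in J_i$,
\[ B^{-1}\Bigl\|\sum\|x_i\|e_{n_i}\Bigr\|\leqslant\Bigl\|\sum x_i\Bigr\|\leqslant B\Bigl\|\sum\|x_i\|e_{n_i}\Bigr\|. \]
\item For each $g\in\G$ there is a constant $C_g$ as follows. Let $\kappa$ be a $g$-tame map on a finite set~$I$, and let $u_\alpha,v_\alpha$ $(\alpha\in I)$ be positive, finitely supported vectors with
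\[ \kappa(\alpha)<\supp u_\alpha\leqslant\supp v_\alpha\qquad\text{and}\qquad\|u_\alpha\|\leqslant\|v_\alpha\|. \]
Then $\|\sum u_\alpha\|\leqslant C_g\|\sum v_\alpha\|$.
\end{enumerate}
\end{definition}

Both properties pass to $E_M$, enumerated in increasing order, for every infinite set~$M$. Taking $u_\alpha=\|v_\alpha\|e_{k+1}$ in (T2), we obtain
\begin{equation}\label{eq:l1}
\sum\|v_\alpha\|\leqslant C_g\Bigl\|\sum v_\alpha\Bigr\|\quad\text{for at most $g(k)$ positive vectors }v_\alpha\in E_{>k}.
\end{equation}

\begin{proposition}
Tsirelson's space is of Tsirelson type.
\end{proposition}

\begin{proof}
Property (T1) is \cite[Proposition~II.4]{CS}. For (T2) we use two further results.
\begin{itemize}
\item The sequences $(e_{h(n)})$ and $(e_n)$ are equivalent in $T$ for every strictly increasing, primitive recursive function $h$ (Bellenot~\cite{Be}).
\item There is $\gamma$ such that $\|\sum u_\alpha\|\leqslant\gamma\|\sum v_\alpha\|$ whenever the finitely supported vectors $u_\alpha,v_\alpha\in T$ are all disjointly supported, $\supp u_\alpha<\supp v_\alpha$ and $\|u_\alpha\|\leqslant\|v_\alpha\|$ (Casazza and Kalton \cite[Proposition~5.12]{CK}).
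\end{itemize}
Given $g$, choose a primitive recursive $h$ with $h(n)\geqslant2g(n)$ and $h(n+1)\geqslant2h(n)$. The intervals $J_n=[h(n),2h(n))$ are successive, and $(e_j)_{j\in J_n}$ is $2$-equivalent to the basis of $\ell_1(J_n)$ by the definition of~$T$. Enumerate $I$ as $\{1,\dots,|I|\}$ so that $\kappa$ is non-decreasing. Then $\alpha\leqslant g(n)$ whenever $n>\kappa(\alpha)$. Set
\[ \tilde u_\alpha=\sum_nu_\alpha(n)e_{h(n)+\alpha-1},\qquad\tilde v_\alpha=\sum_nv_\alpha(n)e_{h(n)+g(n)+\alpha-1}. \]
These vectors are disjointly supported, and $\supp\tilde u_\alpha<\supp\tilde v_\alpha$. If $x$ is a sum of some of the $u_\alpha$, or of some of the $v_\alpha$, and $\tilde x$ is the corresponding sum of new vectors, then $\|P_{J_n}\tilde x\|_{\ell_1}=x(n)$. By (T1) and Bellenot's theorem, $\|x\|$ and $\|\tilde x\|$ agree up to a constant depending only on~$g$. The theorem of Casazza and Kalton now gives~(T2).
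\end{proof}

From here until the end of Section~\ref{sec:K0}, $E$ is of Tsirelson type and $X=E^{(2)}$. Note that $X$ satisfies (T1) with constant~$B^{1/2}$. Hence, if $\N$ is partitioned into finite intervals $J_i$ and $S_i\in\B(X_{J_i})$, then
\begin{equation}\label{eq:diag}
\Bigl\|\bigoplus S_i\Bigr\|\leqslant B\sup\|S_i\|.
\end{equation}

For a finite-to-one map $\pi\colon I\to\N$, let $X[\pi]$ be the completion of $c_{00}(I)$ in the norm
\[ \|x\|_\pi=\Bigl\|\sum_{\alpha\in I}|x(\alpha)|^2e_{\pi(\alpha)}\Bigr\|_E^{1/2}. \]
We call $\pi(\alpha)$ the \emph{position} of~$\alpha$. By (T2), moving coordinates to the left is a bounded operation:
\begin{equation}\label{eq:mono}
\|x\|_{\pi'}^2\leqslant C_g\|x\|_\pi^2\quad\text{whenever $\kappa<\pi'\leqslant\pi$ for some $g$-tame map }\kappa.
\end{equation}
Certain moves to the right are also bounded.

\begin{lemma}\label{lem:move}
Let $\pi\colon I\to\N$ be tame.
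\begin{enumerate}
\item If $\pi\leqslant\pi'\leqslant h\circ\pi$ for some $h\in\G$, then $\|\cdot\|_\pi$ and $\|\cdot\|_{\pi'}$ are equivalent.
\item If $M=\pi(I)$ is infinite, then the bases of $X[\pi]$ and $X_M$ are equivalent up to permutation. In particular, $X_M\cong X_M\oplus X_M\cong X_M\oplus\mathbb K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\pi\leqslant\pi'$, and that there are $g\in\G$ and integers $p_1<p_2<\cdots$ such that the intervals $J_i=[p_i,p_{i+1})$ cover $\pi(I)$ and
\[ |\pi(I)\cap J_i|\leqslant g(p_i),\qquad\pi(\alpha)\in J_i\ \Rightarrow\ \pi'(\alpha)\in J_i\cup J_{i+1}. \]
We claim that the two norms are equivalent. One inequality is~\eqref{eq:mono}. For the other, put $c_i=\sum_{\pi(\alpha)\in J_i}|x(\alpha)|^2$. Applying (T1) to the intervals $J_i\cup J_{i+1}$, separately for even and odd~$i$, gives $\|x\|_{\pi'}^2\lesssim\|\sum c_ie_{p_i}\|_E$. By~\eqref{eq:l1}, $c_i\lesssim\|\sum_{\pi(\alpha)\in J_i}|x(\alpha)|^2e_{\pi(\alpha)}\|_E$. So (T1) gives $\|\sum c_ie_{p_i}\|_E\lesssim\|x\|_\pi^2$, and the claim follows.

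(i). We may suppose that $h(n)\geqslant n$. Take $p_1=1$ and $p_{i+1}=h(p_i)+1$.

(ii). Write $M=\{m_1<m_2<\cdots\}$, and identify $I$ with $\N$ so that $\pi$ is non-decreasing. Then $\pi'(\alpha)=m_\alpha$ satisfies $\pi'\geqslant\pi$. Let $\nu(j)=|\{\alpha:\pi(\alpha)\leqslant m_j\}|$, so that $j\leqslant\nu(j)\leqslant g(m_j)$ if $\pi$ is $g$-tame. Put $n_1=1$, $n_{i+1}=\nu(n_i)+1$ and $p_i=m_{n_i}$. Then $|M\cap J_i|\leqslant\nu(n_i)\leqslant g(p_i)$. If $\pi(\alpha)\in J_i$, then $\alpha\leqslant\nu(n_{i+1})<n_{i+2}$, so $\pi'(\alpha)<p_{i+2}$. Hence the claim applies.
\end{proof}

The next lemma is standard, and for $T^{(2)}$ the one after it goes back to Johnson~\cite{Jo}.

\begin{lemma}\label{lem:lattice}
Let $Z$ be a sequence space, let $F\subseteq Z_{>k}$ be a subspace of dimension at most~$d$, and let $0<\delta\leqslant1$. There are at most $(8d^2/\delta)^{2d}$ positive unit vectors $u_l\in Z_{>k}$ with finite, disjoint supports such that each $f\in F$ is within $\delta\|f\|$ of their span.
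\end{lemma}

\begin{proof}
Take an Auerbach basis $(f_i)$ for $F$, and put $\varphi=\sum|f_i|$, so that $\|\varphi\|\leqslant d$. Partition $\supp\varphi$ into at most $(8d^2/\delta)^{2d}$ sets $S_l$ on each of which every $f_i/\varphi$ oscillates by at most $\delta/(2d^2)$. Each $f_i$ is within $\delta/(2d)$ of the span of the vectors $P_{S_l}\varphi$. Now truncate these vectors far enough out, and normalize them.
\end{proof}

\begin{lemma}\label{lem:hilbert}
For each $g\in\G$ there is a constant $C$ such that, for every $k$ and every closed subspace $Z$ of $X_{>k}$:
\begin{enumerate}
\item each subspace of $Z$ of dimension at most $g(k)$ is $C$-isomorphic to a Hilbert space and is the range of a projection on $Z$ of norm at most $C$;
\item each closed subspace of $Z$ of codimension at most $g(k)$ is the kernel of a projection on $Z$ of norm at most $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
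(i). Apply Lemma~\ref{lem:lattice} to the given subspace $F$ with $\delta=2^{-k}$. The number of vectors $u_l$ is bounded by a fixed member of~$\G$, evaluated at~$k$. Let $u_l^*$ be a norming functional for $u_l$ with the same support. By~\eqref{eq:l1}, the operator $a\colon x\mapsto(u_l^*(x))_l$ from $X$ to $\ell_2$ has norm bounded independently of $k$ and~$F$. Moreover, $\|ax\|\geqslant\|x\|$ on the span of the~$u_l$. Hence $\|af\|\geqslant\|f\|/2$ on $F$ once $k$ exceeds a fixed number~$k_0$. The required projection is $(a|_F)^{-1}\Pi a|_Z$, where $\Pi$ is the orthogonal projection onto~$a(F)$. For $k\leqslant k_0$ the dimension of $F$ is bounded, and Auerbach's lemma suffices.

(ii). Let $q$ be the quotient map. Lift a $\frac12$-net in the unit sphere of the quotient, with at most $25^{g(k)}$ points, to vectors of norm at most~$2$, and let $G$ be their span. Every unit vector in the quotient has a preimage in $G$ of norm at most~$4$. By~(i), $G$ is uniformly Hilbertian, so $q|_G$ has a linear right inverse $r$ whose norm is uniformly bounded. Take the projection~$rq$.
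\end{proof}

\begin{proposition}\label{prop:compare}
The following conditions are equivalent for infinite sets $M,N\subseteq\N$:
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $X_M$ embeds in $X_N$;
\item condition~\eqref{eq:crit} holds;
\item the bases of $X_{M\cup N}$ and $X_N$ are equivalent up to permutation;
\item $X_M$ embeds complementably in $X_N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $N=\{n_1<n_2<\cdots\}$ and $n_0=0$. Clearly (c) implies (d), and (d) implies~(a).

Suppose that $A\colon X_M\to X_N$ is an embedding, and let $Z_i=X_{M\cap(n_{i-1},n_i)}$. Then $A=P_{\leqslant n_{i-1}}A+P_{\geqslant n_i}A$. On $Z_i$, the first summand has rank at most $n_{i-1}$, and the second has rank less than~$n_i$. By Lemma~\ref{lem:hilbert}, both factor through Hilbert spaces with constants independent of~$i$. Hence the spaces $Z_i$ are uniformly Hilbertian. By the parallelogram law, their bases are uniformly equivalent to orthonormal bases, which is~(b).

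Suppose that (b) holds. Let $\pi\colon M\cup N\to N$ take the value $n_i$ on $(n_{i-1},n_i]$. Then $\pi$ is tame and surjective, and $\|\cdot\|_\pi$ is equivalent to the norm of $X_{M\cup N}$ by (b) and~(T1). So (c) follows from Lemma~\ref{lem:move}(ii).
\end{proof}

We can now state the key lemma and deduce the classification from it.

\begin{lemma}\label{lem:key}
Let $E$ be of Tsirelson type, and let $Y$ be an infinite-dimensional complemented subspace of $X=E^{(2)}$.
\begin{enumerate}
\item There is an infinite set $M\subseteq\N$ such that each of $Y$ and $X_M$ embeds complementably in the other.
\item $Y\oplus X\cong X$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:key}]
Let $Y$ and $M$ be as in Lemma~\ref{lem:key}(i). Since $E_M$ is of Tsirelson type, Lemma~\ref{lem:key}(ii) gives $Y\oplus X_M\cong X_M$. On the other hand, $Y\cong Z\oplus X_M$ for some~$Z$, and $X_M\cong X_M\oplus X_M$, so $Y\cong Y\oplus X_M$. Thus $Y\cong X_M$.

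(i). By the above, $P(X)\cong X_M$ and $\ker P\cong X_{M'}$ for some sets $M$ and $M'$, one of which may be finite. Put $L=M\cup M'$. By Lemma~\ref{lem:move}(ii), the basis of $X_M\oplus X_{M'}$ is equivalent to a permutation of the basis of~$X_L$. In particular $X\cong X_L$, so Proposition~\ref{prop:compare} shows that the basis of $X_L$ is equivalent to a permutation of the basis of~$X$. Composing these isomorphisms, we obtain an automorphism $U$ of $X$ which maps $P(X)$ onto $X_N$ and $\ker P$ onto $X_{\N\setminus N}$ for some~$N$.

Clause (ii) is contained in Proposition~\ref{prop:compare}. For (iii), that proposition shows that $X_M\cong X_{M\cup N}\cong X_N$ whenever $X_M$ and $X_N$ embed in each other.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poset}]
By \cite[Lemma~2.3 and Corollary~3.2]{BKL}, condition~\eqref{eq:crit} for $E=T$ is equivalent to $\overline{\langle P_M\rangle}\subseteq\overline{\langle P_N\rangle}$ in~$\B(T)$. So the first statement follows from Theorem~\ref{thm:main}, and the second from \cite[Theorem~1.1]{BKL}.
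\end{proof}

\section{Locating a complemented subspace}\label{sec:locate}
\noindent
We choose blocks on which the diagonal part of a projection is only just too large to be approximated by an operator of small rank.

\begin{proof}[Proof of Lemma~\ref{lem:key}\textup{(i)}]
Let $P$ be a projection onto~$Y$. Take $C\geqslant1$ from Lemma~\ref{lem:hilbert} for $g(k)=2k+2$, and put $\varepsilon=\bigl(2B(1+C)^2\|P\|\bigr)^{-1}$.

Set $m_0=0$. Given $m_{j-1}$, let $m_j$ be the least $m>m_{j-1}$ for which the compression of $P$ to $X_{(m_{j-1},m]}$ has distance greater than $\varepsilon$ from the operators of rank at most~$2m_{j-1}$. To see that $m_j$ exists, take a subspace $F$ of $Y\cap X_{>m_{j-1}}$ of dimension $2m_{j-1}+1$. For large~$m$, the space $P_{\leqslant m}(F)$ has the same dimension, and on it the compression is within $\frac12$ of the identity. The distance in question is then at least~$\frac12$.

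Let $M=\{m_j:j\in\N\}$, $J_j=(m_{j-1},m_j]$ and $D_j=P_{J_j}P|_{X_{J_j}}$. Deleting one row and one column is a change of rank at most two, so the minimality of $m_j$ gives
\begin{equation}\label{eq:DSR}
D_j=S_j+R_j,\qquad\|S_j\|\leqslant\varepsilon,\qquad\operatorname{rank}R_j\leqslant2m_{j-1}+2.
\end{equation}
By Lemma~\ref{lem:hilbert}, there are projections $Q_j$ and $Q_j'$ on $X_{J_j}$, of norm at most $C$ and rank at most $m_{j-1}$, such that $Q_j$ has the same range as $P_{J_j}PP_{\leqslant m_{j-1}}$ and $Q_j'$ has the same kernel as $P_{\leqslant m_{j-1}}P|_{X_{J_j}}$. The operators $Q=\bigoplus Q_j$ and $Q'=\bigoplus Q_j'$ are bounded by~\eqref{eq:diag}. Left multiplication by $1-Q$ annihilates the blocks of $P$ below the diagonal, and right multiplication by $1-Q'$ annihilates those above it. Hence
\[ \Delta:=(1-Q)P(1-Q')=\bigoplus\Delta_j,\quad\text{where}\quad\Delta_j=(1-Q_j)D_j(1-Q_j'). \]

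Since $D_j-\Delta_j$ has rank at most $2m_{j-1}$, we have $\|\Delta_j\|>\varepsilon$. Choose a unit vector $x_j\in X_{J_j}$ and a functional $f_j$ supported in $J_j$ with $\|f_j\|\leqslant1/\varepsilon$ and $f_j(\Delta_jx_j)=1$. By (T1), the maps $e_{m_j}\mapsto x_j$ and $x\mapsto\sum f_j(x)e_{m_j}$ are bounded. They factor the identity of $X_M$ through~$\Delta$, and hence through~$P$. So $X_M$ embeds complementably in~$Y$.

The operators which factor through $X_M$ form an ideal~$\mathscr I$, because $X_M\cong X_M\oplus X_M$. This ideal contains every bounded block-diagonal operator whose $j^{\text{th}}$ block has rank at most $2m_{j-1}+2$. Indeed, by (T1) and Lemma~\ref{lem:hilbert}(i), the range of such an operator lies in a copy of $X[\pi]$ for a tame surjection $\pi$ onto~$M$, and Lemma~\ref{lem:move}(ii) applies. In particular $Q$, $Q'$ and $\bigoplus R_j$ belong to~$\mathscr I$. Therefore $P-S\in\mathscr I$, where
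\[ S=\bigoplus(1-Q_j)S_j(1-Q_j'). \]
By \eqref{eq:diag} and \eqref{eq:DSR}, $\|PS\|\leqslant\frac12$. So $P(P-S)|_Y=1-PS|_Y$ is an invertible operator on $Y$ which factors through~$X_M$, and hence $Y$ embeds complementably in~$X_M$.
\end{proof}

\section{The vanishing of $K_0$}\label{sec:K0}
\noindent
We use the topological $K$-theory of real and complex Banach algebras; see \cite{Ka,Wo}. The functors $K_n$ have period~$8$, and a closed ideal $\C$ of a Banach algebra $\D$ gives an exact sequence
\begin{equation}\label{eq:exact}
K_0(\C)\to K_0(\D)\to K_0(\D/\C)\to K_{-1}(\C).
\end{equation}
The group $K_0(\B(X))$ is the Grothendieck group of the isomorphism classes of complemented subspaces of finite powers of~$X$. As $X\cong X\oplus X$, the class of $Y$ vanishes if and only if $Y\oplus X\cong X$. Hence Lemma~\ref{lem:key}(ii) follows from Theorem~\ref{thm:K}(i), which we prove in this section.

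We also need Krivine's inequality \cite[Theorem~1.f.14]{LT}: for an operator $S$ on a Banach lattice,
\begin{equation}\label{eq:krivine}
\Bigl\|\Bigl(\sum|Sx_i|^2\Bigr)^{1/2}\Bigr\|\leqslant c\,\|S\|\,\Bigl\|\Bigl(\sum|x_i|^2\Bigr)^{1/2}\Bigr\|,
\end{equation}
where $c$ is an absolute constant. The complex case follows by taking real and imaginary parts.

\begin{definition}
A \emph{graded space} is a space $V=X[\pi]$ together with a map $\kappa\colon I\to\N_0$ on its index set such that $\kappa<\pi$. Let $V_k$ be the closed span of the unit vectors of \emph{grade} $\kappa(\alpha)=k$. An operator $A\colon V\to V'$ is \emph{graded} if it maps $V_k$ into $V_k'$ for each~$k$; we then write $A=(A_k)$. The space $V$ is \emph{small} if $\kappa$ is tame, in which case $\pi$ is tame too.
\end{definition}

Let $W$ be the graded space with index set $\{(k,s):0\leqslant k<s\}$, where $(k,s)$ has grade $k$ and position~$s$. Thus $W_k=X_{>k}$, and $\|(x_k)\|=\|(\sum|x_k|^2)^{1/2}\|_X$. It is not small, but its position map is tame, so $W\cong X$ by Lemma~\ref{lem:move}(ii).

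Let $\D$ be the Banach algebra of graded operators on~$W$. Let $\C_0$ be the ideal of all $A\in\D$ such that $\operatorname{rank}A_k\leqslant g(k)$ for some $g\in\G$ and all~$k$, and let $\C$ be its closure.

\begin{proposition}\label{prop:C}
$K_{-1}(\C)=0$, and the inclusion $\C\subseteq\B(W)$ induces the zero map on~$K_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:K}\textup{(i)}, assuming Proposition~\ref{prop:C}]
For $S\in\B(X)$, the operator with components $P_{>k}S|_{X_{>k}}$ belongs to $\D$ by~\eqref{eq:krivine}. This assignment is multiplicative up to an error of rank at most $k$ in grade~$k$. It therefore defines a continuous homomorphism $\Phi\colon\B(X)\to\D/\C$.

Define homomorphisms $\epsilon\colon\D\to\B(X)$ and $\psi\colon\D\to\D$ by $\epsilon(A)=A_0$ and $\psi(A)_k=A_{k+1}P_{>k+1}$. Let $\iota\colon\D\to\B(W)\cong\B(X)$ be the inclusion. For an idempotent matrix $p$ over~$\D$, the range of $p$ is isomorphic to the direct sum of the ranges of $\epsilon(p)$ and $\psi(p)$. Hence, on $K_0(\D)$,
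\begin{equation}\label{eq:swindle}
\iota_*=\epsilon_*+\iota_*\psi_*.
\end{equation}
Moreover, $\psi$ preserves $\C$, and the induced map on $\D/\C$ fixes each~$\Phi(S)$. This is because the compressions of $S$ to $X_{>k}$ and $X_{>k+1}$ differ by an operator of rank at most two.

Let $y\in K_0(\B(X))$. Since $K_{-1}(\C)=0$, the class $\Phi_*y$ lifts to some $x\in K_0(\D)$ by~\eqref{eq:exact}. Then $x-\psi_*x$ vanishes in $K_0(\D/\C)$, so it comes from~$K_0(\C)$. Now~\eqref{eq:swindle} and Proposition~\ref{prop:C} give $\epsilon_*x=\iota_*(x-\psi_*x)=0$.

Finally, $\epsilon$ maps $\C$ into the compact operators $\mathscr K(X)$. The induced map $\D/\C\to\B(X)/\mathscr K(X)$, composed with~$\Phi$, is the quotient map. Hence $y=y-\epsilon_*x$ comes from $K_0(\mathscr K(X))$. The basis of $X$ is shrinking because $X$ is $2$-convex, so this group is generated by the class of a projection of rank one. That class is zero in $K_0(\B(X))$ because $X\oplus\mathbb K\cong X$. Thus $y=0$.
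\end{proof}

It remains to prove Proposition~\ref{prop:C}. We treat both assertions at once by working with families of invertible operators. Fix a sphere $\Omega=S^{n-1}$, where $n\geqslant2$. For a Banach algebra~$\mathscr A$, put $K^\Omega(\mathscr A)=K_1(C(\Omega,\mathscr A))$. Its elements are the stable homotopy classes of invertible-valued maps $1+A$, where $A\colon\Omega\to M_m(\mathscr A)$ is continuous. The group $K_n(\mathscr A)$ is a natural direct summand of $K^\Omega(\mathscr A)$.

If $x$ and $y$ are rectangular matrices over $C(\Omega,\mathscr A)$ and $1+xy$ is invertible, then so is $1+yx$, and
\begin{equation}\label{eq:xy}
[1+xy]=[1+yx].
\end{equation}
Indeed, $\operatorname{diag}(1+xy,1)$ and $\operatorname{diag}(1,1+yx)$ both arise from $\left(\begin{smallmatrix}1&-x\\y&1\end{smallmatrix}\right)$ by elementary block row and column operations.

\begin{lemma}\label{lem:embed}
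For every small space $V$, there are graded operators $j\colon V\to W$ and $q\colon W\to V$ with $qj=1$.
\end{lemma}

\begin{proof}
List the indices of each grade so that $\pi$ is non-decreasing, and put $\pi'(\alpha)=\pi(\alpha)+i$ if $\alpha$ is the $i^{\text{th}}$ in its list. By Lemma~\ref{lem:move}(i), the norms $\|\cdot\|_\pi$ and $\|\cdot\|_{\pi'}$ are equivalent. The injection $\alpha\mapsto(\kappa(\alpha),\pi'(\alpha))$ identifies $X[\pi']$ with the range of a basis projection on~$W$.
\end{proof}

A \emph{unit} on a small space $V$ is a continuous map $v$ from $\Omega$ to the invertible graded operators on~$V$. It determines a class
\[ [v]=[1+j(v-1)q]\in K^\Omega(\C). \]
Here we may use any graded operators $j\colon V\to W^m$ and $q\colon W^m\to V$ with $qj=1$. To see that the choice does not matter, let $j',q'$ be another pair and apply~\eqref{eq:xy} with $x=j(v-1)q'$ and $y=j'q$. It follows that $[v]$ is invariant under homotopy and under conjugation by graded isomorphisms, and that it is additive on products and on finite direct sums.

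The next two lemmas show that every class has this form.

\begin{lemma}\label{lem:factor}
Let $g\in\G$ and $\varepsilon>0$, and let $F_k\subseteq X_{>k}$ be subspaces with $\dim F_k\leqslant g(k)$. There are a small space $V$ and graded operators $a\colon W\to V$ and $b\colon V\to W$ such that
\[ \sum_{k\geqslant0}\|(b_ka_k-1)|_{F_k}\|\leqslant\varepsilon. \]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:lattice} to $F_k$ with $\delta=2^{-k}$. We obtain at most $g_1(k)$ vectors $u_{k,l}$, where $g_1\in\G$. Put $\eta=\eta_k=2^{-k}/g_1(k)$.

With each $u=u_{k,l}$ we associate a list of triples $(\varphi_\alpha,\pi(\alpha),z_\alpha)$, each consisting of a functional, a position and a vector. For each $s$ with $u(s)>\eta$, take the triple $(e_s^*,s,e_s)$. Write the remaining part of $u$ as a sum of successive vectors $y_1+\dots+y_r+y_{r+1}$, where $r\geqslant0$, $\eta\leqslant\|y_i\|\leqslant2\eta$ for $i\leqslant r$, and $\|y_{r+1}\|<\eta$. For $1\leqslant i<r$, take the triple
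\[ \bigl(y_{i+1}^*,\ \min\supp y_{i+1},\ y_i/\|y_{i+1}\|\bigr), \]
where $y_{i+1}^*$ is a norming functional for $y_{i+1}$ with the same support. The triples associated with $u$ satisfy $\|\sum\varphi_\alpha(u)z_\alpha-u\|\leqslant3\eta$.

Suppose that $u$ has $2t$ successive pieces of norm at least~$\eta$. The last $t$ of them lie in~$X_{>t}$, so $t\eta^2\lesssim1$ by~\eqref{eq:l1}. Hence the number of triples associated with $u$ is $\lesssim\eta_k^{-2}$. Give the triples associated with the vectors $u_{k,l}$ grade~$k$. They then index a small space~$V$. By construction,
\[ \|\varphi_\alpha\|=1,\qquad\|z_\alpha\|\leqslant2,\qquad\kappa(\alpha)<\supp z_\alpha\leqslant\pi(\alpha)\leqslant\supp\varphi_\alpha. \]
Within each grade, the $\varphi_\alpha$ are disjointly supported, and so are the~$z_\alpha$.

Define $a_kx=(\varphi_\alpha(x))_{\kappa(\alpha)=k}$ and $b_k(c_\alpha)=\sum_{\kappa(\alpha)=k}c_\alpha z_\alpha$. For finitely supported $x=(x_k)\in W$ and $c\in V$, property (T2) gives
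\begin{align*}
\|ax\|^2&=\Bigl\|\sum_\alpha|\varphi_\alpha(x_{\kappa(\alpha)})|^2e_{\pi(\alpha)}\Bigr\|_E\lesssim\Bigl\|\sum_\alpha|P_{\supp\varphi_\alpha}x_{\kappa(\alpha)}|^2\Bigr\|_E\leqslant\|x\|^2,\\
\|bc\|^2&=\Bigl\|\sum_\alpha|c_\alpha|^2|z_\alpha|^2\Bigr\|_E\lesssim\Bigl\|\sum_\alpha|c_\alpha|^2e_{\pi(\alpha)}\Bigr\|_E=\|c\|^2.
\end{align*}
So $a$ and $b$ are bounded. A unit vector $f\in F_k$ is within $2^{-k}$ of a combination of the $u_{k,l}$ whose coefficients have modulus at most~$2$. Therefore
\[ \|(b_ka_k-1)f\|\leqslant6g_1(k)\eta_k+(\|ba\|+1)2^{-k}=(\|ba\|+7)2^{-k}. \]
Choose $k_0$ so that the sum of these bounds over $k>k_0$ is at most~$\varepsilon/2$. For each $k\leqslant k_0$, replace the triples of grade $k$ with $(e_s^*,s,e_s)$ for $k<s\leqslant s_0$, so that $b_ka_k=P_{(k,s_0]}$. The space $V$ remains small and the operators remain bounded. The conclusion holds when $s_0$ is large enough.
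\end{proof}

\begin{lemma}\label{lem:represent}
Every element of $K^\Omega(\C)$ is the class of a unit on a small space.
\end{lemma}

\begin{proof}
Let the element be represented by $1+A$, where $A\colon\Omega\to M_m(\C)$. Using a partition of unity, we may suppose that $A$ takes its values in a finite-dimensional subspace of~$M_m(\C_0)$. Then there are spaces $F_k$, as in Lemma~\ref{lem:factor}, which contain the ranges of the $k^{\text{th}}$ components of all entries of all the matrices~$A(t)$.

Take $V$, $a$ and $b$ from that lemma, and let $a$ and $b$ act diagonally between $W^m$ and~$V^m$. The norm of an element of $\D$ is at most the sum of the norms of its components. So for small $\varepsilon$, the map $1+baA$ is invertible and homotopic to $1+A$. Hence $v=1+aAb$ is a unit on~$V^m$. Choose $j$ and $q$ for $V^m$ by Lemma~\ref{lem:embed}. Then~\eqref{eq:xy}, with $x=bq$ and $y=jaA$, gives $[1+baA]=[v]$.
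\end{proof}

A unit on a small space is \emph{flat} if the index set has a partition into finite sets $I^\lambda$, on each of which $\kappa$ and $\pi$ are constant, such that the unit leaves the span of each $I^\lambda$ invariant. In that case the $C^*$-algebra
\begin{equation}\label{eq:H}
\HH=\Bigl(\bigoplus_\lambda\B(\ell_2(I^\lambda))\Bigr)_{\ell_\infty}
\end{equation}
acts isometrically on the space. The class of the unit therefore comes from $K^\Omega(\HH)$ under the homomorphism $\theta\colon\HH\to\C$ given by $\theta(h)=jhq$.

To reduce a general unit to flat ones, we move the coordinates of each grade to the left, one position at a time. Let $V$ be small, and put $I_k=\kappa^{-1}(k)$. If $I_k\neq\emptyset$, let $r(k,0)<\dots<r(k,n_k)$ be the values of $\pi$ on~$I_k$. Let $\Lambda_*$ be the set of all these pairs $(k,i)$.

Suppose that $\Lambda\subseteq\Lambda_*$, and that either $\rho\colon\Lambda\to\N$ satisfies $\rho(k,i)>k$, or $\rho=\infty$. Define a small space $V(\Lambda,\rho)$ as follows. Its indices are the pairs $(\lambda,\alpha)$ with $\lambda=(k,i)\in\Lambda$ and $\alpha\in I_k$. Such a pair has grade $k$ and position $\min\{\pi(\alpha),\rho(\lambda)\}$. Thus its vectors are families $x=(x_\lambda)$ with $x_{(k,i)}\in V_k$, and we denote its norm by $\|\cdot\|_\rho$. A graded operator $A$ on $V$ acts on such families by $(Ax)_{(k,i)}=A_kx_{(k,i)}$.

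Write $|\cdot|_2$ for the Euclidean norm on $V_k$ and for the associated operator norm. By~\eqref{eq:l1}, it is equivalent to the norm of $V_k$, uniformly in~$k$. In particular $|A_k|_2\lesssim\|A\|$.

\begin{lemma}\label{lem:crush}
$\|Ax\|_\rho\lesssim\|A\|\,\|x\|_\rho$ for every graded operator $A$ on $V$ and every finitely supported $x\in V(\Lambda,\rho)$.
\end{lemma}

\begin{proof}
For $\rho=\infty$, apply~\eqref{eq:krivine} in the lattice $V$ to the vectors $\sum_kx_{(k,i)}$, $i\geqslant0$. In general, write $x=x'+x''$, where $x'$ is the part of $x$ on the indices with $\pi(\alpha)<\rho(\lambda)$. By~\eqref{eq:mono},
\[ \|Ax'\|_\rho\lesssim\|Ax'\|_\infty\lesssim\|A\|\,\|x'\|_\infty=\|A\|\,\|x'\|_\rho. \]
All coordinates of $x''_\lambda$ have position $\rho(\lambda)$, and all coordinates of $(Ax'')_\lambda$ have position at most $\rho(\lambda)$. So~\eqref{eq:mono} also gives
\[ \|Ax''\|_\rho^2\lesssim\Bigl\|\sum_\lambda|(Ax'')_\lambda|_2^2\,e_{\rho(\lambda)}\Bigr\|_E\lesssim\|A\|^2\Bigl\|\sum_\lambda|x''_\lambda|_2^2\,e_{\rho(\lambda)}\Bigr\|_E=\|A\|^2\|x''\|_\rho^2.\qedhere \]
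\end{proof}

Hence a unit $v$ on $V$ induces a unit $v(\Lambda,\rho)$ on $V(\Lambda,\rho)$. The following lemma is the main step.

\begin{lemma}\label{lem:flat}
For every unit $v$ on a small space, there are flat units $v_\flat$, $w^+$ and $w^-$ such that $[v]=[v_\flat]+[w^+]-[w^-]$.
\end{lemma}

\begin{proof}
Let $\Lambda=\{(k,i)\in\Lambda_*:i\geqslant1\}$, $\rho^+(k,i)=r(k,i)$ and $\rho^-(k,i)=r(k,i-1)$. We decompose $v(\Lambda_*,r)$ in two ways. The pairs $(k,0)$ carry a flat unit~$v_\flat$, and the other pairs carry $v(\Lambda,\rho^+)$. Alternatively, the pairs $(k,n_k)$ carry a copy of~$v$, and the other pairs carry a copy of $v(\Lambda,\rho^-)$. Therefore
\begin{equation}\label{eq:telescope}
[v]=[v_\flat]+[v(\Lambda,\rho^+)]-[v(\Lambda,\rho^-)].
\end{equation}

For $\lambda=(k,i)\in\Lambda$, split $I_k$ into the sets
\[ L_\lambda=\{\alpha:\pi(\alpha)\leqslant\rho^-(\lambda)\}\qquad\text{and}\qquad R_\lambda=\{\alpha:\pi(\alpha)\geqslant\rho^+(\lambda)\}. \]
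With respect to this splitting, write
\[ v_k(t)=\begin{pmatrix}v_{11}^\lambda(t)&v_{12}^\lambda(t)\\v_{21}^\lambda(t)&v_{22}^\lambda(t)\end{pmatrix}, \]
so that $v_{21}^\lambda$ maps from $L_\lambda$ to~$R_\lambda$. Choose $K$ such that $|v_k(t)^{-1}|_2\leqslant K$ for all $k$ and~$t$. Let $\Lambda_1$ be the set of $\lambda\in\Lambda$ with $|v_{21}^\lambda(t)|_2>1/(2K)$ for some $t\in\Omega$, and let $\Lambda_2=\Lambda\setminus\Lambda_1$. The difference in~\eqref{eq:telescope} is the sum of the corresponding differences for $\Lambda_1$ and~$\Lambda_2$.

\emph{The contribution of $\Lambda_1$.} We claim that, for finitely supported $c_\lambda\geqslant0$,
\begin{equation}\label{eq:bridge}
\Bigl\|\sum_{\lambda\in\Lambda_1}c_\lambda e_{\rho^+(\lambda)}\Bigr\|_E\lesssim\Bigl\|\sum_{\lambda\in\Lambda_1}c_\lambda e_{\rho^-(\lambda)}\Bigr\|_E.
\end{equation}
Since $v(\Omega)$ is compact, there is a finite set $\Omega_0\subseteq\Omega$ such that each $\lambda\in\Lambda_1$ satisfies $|v_{21}^\lambda(t)|_2>1/(4K)$ for some $t\in\Omega_0$. By splitting $\Lambda_1$ into finitely many parts, we may suppose that the same $t$ works for every~$\lambda$. Choose $y_\lambda$ supported in $L_\lambda$ with $|y_\lambda|_2=1$ and $|v_{21}^\lambda(t)y_\lambda|_2>1/(4K)$, and put $x=(c_\lambda^{1/2}y_\lambda)\in V(\Lambda_1,\infty)$. Then
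\[ \Bigl\|\sum c_\lambda e_{\rho^+(\lambda)}\Bigr\|_E\lesssim\|v(t)x\|_\infty^2\lesssim\|x\|_\infty^2\lesssim\Bigl\|\sum c_\lambda e_{\rho^-(\lambda)}\Bigr\|_E. \]
The outer inequalities follow from~\eqref{eq:mono}, and the middle one from Lemma~\ref{lem:crush}. This proves~\eqref{eq:bridge}.

The spaces $V(\Lambda_1,\rho^+)$ and $V(\Lambda_1,\rho^-)$ differ only in that the indices in $R_\lambda$ have position $\rho^+(\lambda)$ in the first and $\rho^-(\lambda)$ in the second. By \eqref{eq:mono} and~\eqref{eq:bridge}, their norms are equivalent. Hence $[v(\Lambda_1,\rho^+)]=[v(\Lambda_1,\rho^-)]$.

\emph{The contribution of $\Lambda_2$.} Let $\lambda=(k,i)\in\Lambda_2$, and denote the blocks of $v_k(t)^{-1}$ by~$\bar v_{pq}^\lambda$. Then $v_{22}^\lambda\bar v_{22}^\lambda=1-v_{21}^\lambda\bar v_{12}^\lambda$, and the last term has Euclidean norm at most~$\frac12$. So the square matrix $v_{22}^\lambda(t)$ is invertible, and its inverse has Euclidean norm at most~$2K$.

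Write $V(\Lambda_2,\rho^\pm)=V_L\oplus V_R^\pm$, according to the splittings $L_\lambda\cup R_\lambda$. The space $V_L$ is the same for both signs. The matrices $v_{22}^\lambda$ define a flat unit $w^\pm$ on~$V_R^\pm$. The other three blocks define bounded, graded operators for either sign, by Lemma~\ref{lem:crush}. We have
\[ v(\Lambda_2,\rho^\pm)=\begin{pmatrix}1&v_{12}v_{22}^{-1}\\0&1\end{pmatrix}\begin{pmatrix}v_{11}-v_{12}v_{22}^{-1}v_{21}&0\\0&w^\pm\end{pmatrix}\begin{pmatrix}1&0\\v_{22}^{-1}v_{21}&1\end{pmatrix}. \]
The outer factors are homotopic to the identity. The Schur complement $v_{11}-v_{12}v_{22}^{-1}v_{21}$ is a unit on $V_L$ which does not depend on the sign. Therefore
\[ [v(\Lambda_2,\rho^+)]-[v(\Lambda_2,\rho^-)]=[w^+]-[w^-], \]
and the conclusion follows from~\eqref{eq:telescope}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:C}]
By Lemmas~\ref{lem:represent} and~\ref{lem:flat}, $K^\Omega(\C)$ is generated by the subgroups $\theta_*K^\Omega(\HH)$, where $\HH$ ranges over the algebras~\eqref{eq:H}. By naturality, $K_n(\C)$ is generated by the subgroups $\theta_*K_n(\HH)$. Taking $n=7$ and $n=8$, we obtain the same statement for $K_{-1}$ and~$K_0$.

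We have $K_{-1}(\HH)=0$. Indeed, in the complex case its elements are represented by families $(u_\lambda)$ of unitary matrices. In the real case they are represented by families of symmetric complex unitary matrices, with homotopies taken through such families~\cite{BL}. In both cases, write $u_\lambda=\exp(\mathrm ih_\lambda)$, where $h_\lambda$ is a Hermitian polynomial in $u_\lambda$ of norm less than~$4$. The path $(\exp(\mathrm ish_\lambda))_\lambda$, $0\leqslant s\leqslant1$, joins $(u_\lambda)$ to the identity, and it consists of symmetric matrices in the real case. Hence $K_{-1}(\C)=0$.

The group $K_0(\HH)$ is generated by the classes of diagonal projections $p\in\HH$, because orthogonal projections in matrix algebras are unitarily diagonalizable. The range $Z$ of $\theta(p)$ is isomorphic to $X[\pi]$ for a tame map~$\pi$. So $Z\oplus X\cong X$ by Lemma~\ref{lem:move}(ii), and the class of $\theta(p)$ vanishes in $K_0(\B(W))$.
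\end{proof}

\section{The group of invertible operators}\label{sec:K1}
\noindent
In this section $X=T$ and $p=1$, or $X=T^{(2)}$ and $p=2$. Powers of $X$ carry the $\ell_p$-sum norm, and basis projections act diagonally on them. Let $\Gamma_p$ be the ideal of operators which factor through an $L_p(\mu)$-space, with factorization norm~$\gamma_p$. We need three observations.

First, for operators $S$ on a fixed power of~$X$,
\begin{equation}\label{eq:corner}
\gamma_p(P_{>k}SP_{\leqslant k})\lesssim\|S\|\qquad(k\in\N).
\end{equation}
It suffices to check this on~$X$. Expand $P_{>k}SP_{\leqslant k}$ in an Auerbach basis for its range, and apply Lemma~\ref{lem:lattice} with $\delta=1/k$. This changes the operator by at most $\|S\|$ in nuclear norm, and moves its range into the span of the vectors~$u_l$. By~\eqref{eq:l1}, that span is uniformly isomorphic to an $\ell_p^N$-space.

Second, $\gamma_p$ is lower semicontinuous in the weak operator topology. This holds because $X$ is reflexive and ultraproducts of $L_p$-spaces are $L_p$-spaces.

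Third, every operator in $\Gamma_p$ on a power of $X$ is compact. For $p=1$ this follows from reflexivity and the Dunford--Pettis property of~$L_1(\mu)$. For $p=2$, a non-compact operator from $X$ into a Hilbert space would give a normalized block sequence with a lower $2$-estimate. That sequence would span a copy of~$\ell_2$, which $T^{(2)}$ does not contain.

\begin{proof}[Proof of Theorem~\ref{thm:K}\textup{(ii)}]
For a finite interval $J=[a,b]$, let $U_J\in\B(X_J)$ be the cyclic permutation $e_a\mapsto e_{a+1}\mapsto\dots\mapsto e_b\mapsto e_a$. The left and right shifts on $X$ are bounded by~(T1), so the operators $U_J^{\pm1}$ are uniformly bounded. Call $J$ \emph{$L$-trivial} if there are operators $w_1,\dots,w_L$ and $G$ on $X_J^L$ such that
\[ U_J\oplus1=w_1\cdots w_L+G,\qquad\|w_i-1\|\leqslant\tfrac12,\qquad\gamma_p(G)\leqslant L. \]
This property persists when $L$ is increased.

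We claim that for all $a$ and $L$, some interval $[a,b]$ is not $L$-trivial. Suppose otherwise. Extend all the operators to $X_{\geqslant a}^L$, using zero for $G$ and the identity for the others. Let $\Lim$ denote the weak operator limit as $b\to\infty$ along a free ultrafilter. Consider bounded families $w_b$ and $w_b'$ with limits $w$ and~$w'$. For each~$k$, the operators $P_{\leqslant k}(w_b'-w')P_{\leqslant k}$ tend to zero in norm, so
\[ \bigl(\Lim w_bw_b'-ww'\bigr)P_{\leqslant k}=\Lim w_bP_{>k}(w_b'-w')P_{\leqslant k}. \]
By~\eqref{eq:corner}, the $\gamma_p$-norm of this operator is bounded independently of~$k$. Hence $\Lim w_bw_b'-ww'$ belongs to~$\Gamma_p$, and so it is compact. The limit of the operators $G$ is compact for the same reason. It follows that $\Lim(U_{[a,b]}\oplus1)$ is a compact perturbation of a product of $L$ invertible operators. But this limit is the direct sum of the right shift and the identity, which has Fredholm index~$-1$. The claim follows.

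Choose intervals $J_1<J_2<\cdots$ such that $J_n$ is not $n$-trivial. For $A\subseteq\N$, let $U_A$ act as $U_{J_n}$ on $X_{J_n}$ for $n\in A$, and fix the remaining basis vectors. By (T1), $U_A$ is bounded and invertible.

Suppose that $U_A$ and $U_{A'}$ have the same class in $K_1(\B(X))$. Then $U_AU_{A'}^{-1}\oplus1=v_1\cdots v_l$ on some power of~$X$, where $\|v_i-1\|\leqslant\frac12$. For $J=[a,b]$ and operators $v,v'$ on that power,
\[ P_Jvv'P_J-P_JvP_Jv'P_J=P_JvP_{<a}v'P_J+P_JvP_{>b}v'P_J, \]
and the $\gamma_p$-norm of the right-hand side is $\lesssim\|v\|\,\|v'\|$ by~\eqref{eq:corner}. Compressing the product $v_1\cdots v_l$ to $J_n$, we therefore find a single $L$ such that $J_n$ is $L$-trivial for every $n\in A\setminus A'$. Hence $A\setminus A'$ is finite.

An almost disjoint family of $\mathfrak c$ infinite sets $A$ thus gives $\mathfrak c$ distinct classes in $K_1(\B(X))$, and hence $\mathfrak c$ components. There can be no more, because $|\B(X)|=\mathfrak c$.
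\end{proof}

\section{Some open questions}\label{sec:open}
\noindent
Is every projection on $T$, or on its $p$-convexification for $p\neq2$, similar to a basis projection? Section~\ref{sec:K0} uses the exponent $2$ in two essential places. One is that the square function defining $W$ is compatible both with arbitrary operators, through~\eqref{eq:krivine}, and with moving coordinates, through~(T2). The other is that the algebras~\eqref{eq:H} are $C^*$-algebras.

For $T$, the second point suggests the following finite-dimensional question. Let $u$ be a complex $n\times n$ matrix such that $u$ and $u^{-1}$ have norm at most $K$ on~$\ell_1^n$. For some $N$, can $u\oplus1$ be joined to the identity on $\ell_1^N$ by a path along which all matrices and their inverses have norm bounded by a function of $K$ alone?

Finally, does every complemented subspace of a weak Hilbert space with an unconditional basis have an unconditional basis?

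\end{document}
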